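\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mL}{\mathrm L}
\newcommand{\mR}{\mathrm R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{The monodromy of modular links and the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite union of modular knots is a fibered link in $S^3$. We describe its monodromy through a noncommutative period relation and determine the asymptotics of its dilatation $\lambda$. For the link of a real quadratic field, $h_D\log\varepsilon_D\cdot\log\lambda$ tends to $\pi^2s_0/12$, where $s_0=2.478\ldots$ solves $\zeta(s-1)=2\zeta(s)$. The corresponding law holds for almost all individual modular knots. As the link exhausts all modular knots, the rescaled dynamical zeta function of the monodromy converges to $\zeta(s)/(2\zeta(s)-\zeta(s-1))$ times a product over closed geodesics. This provides the connection between the Riemann zeta function and dynamical zeta functions for which Ghys asked.
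\end{abstract}

\maketitle

\section{Introduction}

In 1983, Birman--Williams \cite{BW} proved that every finite union of periodic orbits of the geometric Lorenz flow is a fibered link, and suggested that the fibrations might have a natural limit as the link grows. Ghys \cite{Gh} later found the same links among the closed geodesics of the modular surface. He asked for an arithmetical description of their fibrations, and he hoped that the limit would connect the Riemann zeta function with dynamical zeta functions. His companion question on linking numbers has been answered by Duke--Imamo\={g}lu--T\'oth \cite{DIT}, Simon \cite{Si} and Matsusaka \cite{Ma}, the last of whom treats individual knots by rational period functions of weight $2$. Here we describe the fibrations by a noncommutative version of these period functions, and we show that the Riemann zeta function does govern their limit.

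A primitive hyperbolic conjugacy class $\gamma$ of positive trace in $\SL_2(\Z)$ defines a closed geodesic of length $\ell_\gamma$ and a \emph{modular knot} $C_\gamma$ in the trefoil complement $\SL_2(\Z)\backslash\SL_2(\R)\subset S^3$. A \emph{modular link} $K$ is a finite nonempty union of modular knots, oriented by the flow, and $\ell(K)$ is the sum of their lengths. Let $X\subset(0,\infty)$ be the finite set of attracting fixed points of those matrices in the classes of $K$ whose entries are all positive. A \emph{gap} is a component of $(0,\infty)\setminus X$. Let $m(x)$ be the number of points of $X$ between $1$ and $x$, with a minus sign if $x<1$. In terms of the rational period functions $\rho_\gamma$ of \cite{Ma},
\[
m(x)=-\frac1{2\pi}\operatorname{Im}\int_1^x\sum_{C_\gamma\subset K}\rho_\gamma(z)\,dz\qquad(x\notin X),
\]
where the path lies in the upper half-plane. This step function satisfies $m(x)=m(x+1)+m(x/(x+1))$, a three-term relation of Lewis--Zagier type \cite{LZ}. Its noncommutative form determines the whole link group.

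\begin{theorem}\label{thm:A}
The group $G=\pi_1(S^3\setminus K)$ has generators $g(x)$, depending only on the gap of $x$, and defining relations
\begin{equation}\label{eq:three}
g(x)=g(x+1)\,g\Bigl(\frac{x}{x+1}\Bigr).
\end{equation}
For a suitable orientation of the base circle, the fibration induces the homomorphism $\deg\colon G\to\Z$, $g(x)\mapsto m(x)$. Up to homotopy equivalence, the fiber and the monodromy are the finite graph $\cG$ and the map $\psi$ constructed from $m$ in Section~\ref{sec:fiber}.
\end{theorem}

Let $f$ be the monodromy. Its \emph{dilatation} $\lambda(K)$ is the largest stretch factor of its pseudo-Anosov pieces, or $1$ if there are none. Equivalently, it is the growth rate of the action of $f$ on the fundamental group of the fiber \cite{FLP}. The closest earlier result is due to Dehornoy \cite{De}. For a Lorenz knot of genus $g$ and braid index $b$, he bounded the eigenvalues of $f$ on homology by $(2g)^{4/(b-1)}$, and he conjectured a similar bound for $\lambda$. We obtain an asymptotic formula. Put
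\begin{equation}\label{eq:E}
E(s)=\sum_{c\ge2}\frac{\varphi(c)}{c^s}=\frac{\zeta(s-1)}{\zeta(s)}-1\qquad(s>2),
\end{equation}
and let $s_0=2.478\ldots$ be the unique solution of $E(s)=1$.

\begin{theorem}\label{thm:B}
We have $\ell(K)\log\lambda(K)\to\pi^2s_0/3$ in each of the following cases.
\begin{enumerate}
\item[(a)] $K$ is the union of all modular knots of length at most $T$, and $T\to\infty$.
\item[(b)] $K=K_D$ is the union of the modular knots of fundamental discriminant $D$, and $D\to\infty$.
\item[(c)] $K$ is a single knot, whose length tends to infinity within a certain set of modular knots of density one (ordered by length).
\end{enumerate}
In particular, if $h_D$ and $\varepsilon_D$ are the class number and the fundamental unit of $\Q(\sqrt D)$, then
\[
h_D\log\varepsilon_D\cdot\log\lambda(K_D)\longrightarrow\frac{\pi^2s_0}{12}=2.038\ldots.
\]
\end{theorem}

In the limit, the zeta function of the monodromy recovers the whole function \eqref{eq:E}. Let $P_k$ be the sum of the absolute values of the indices of the Nielsen fixed point classes of $f^k$. This is the absolute Lefschetz number of Jiang \cite{Ji}, a count of periodic points that depends only on the isotopy class of $f$. Like $\lambda$, it does not change when $f$ is inverted. Define
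\[
\zeta_K(t)=\exp\sum_{k\ge1}\frac{P_k}{k}t^k,\qquad
\zeta_{\mathrm{geo}}(s)=\prod_\gamma\bigl(1-e^{-s\ell_\gamma}\bigr)^{-1},\qquad
\kappa=\frac{3}{\pi^2}\,\ell(K),
\]
where the product runs over all modular knots.

\begin{theorem}\label{thm:C}
Put $\nu=2$ in case \textup{(a)} and $\nu=1$ in cases \textup{(b)} and \textup{(c)}. Locally uniformly for $\operatorname{Re}s>s_0$,
\[
\zeta_K\bigl(e^{-s/\kappa}\bigr)\longrightarrow\frac{\zeta(s)}{2\zeta(s)-\zeta(s-1)}\;\zeta_{\mathrm{geo}}(s/2)^{\nu}.
\]
\end{theorem}

The closed geodesics account for the second factor, and by themselves they would suggest the constant $2$ in place of $s_0$. The dominant periodic orbits of the monodromy are of another kind. They are indexed by cyclic words in fractions $a/c\in(0,1)$, that is, by chains of geodesics from the cusp to itself. Their indices alternate in sign with the length of the word, and the main task is to show that they do not cancel.

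Section~\ref{sec:2} contains the proof of Theorem~\ref{thm:A} and a formula for the fixed points of the monodromy. Section~\ref{sec:3} establishes the two limit theorems under two conditions on $m$. These conditions are verified in Section~\ref{sec:4}, where case (b) uses Duke's theorem and the Burgess bound.

\section{The period relation and the fibration}\label{sec:2}

Write $\mL x=x/(x+1)$ and $\mR x=x+1$. The matrices with positive entries in a class $\gamma$ are the cyclic permutations of a word in $\mL$ and $\mR$ containing both letters; see \cite[Section~3.2]{Ma}. Split $X=X_\mL\sqcup X_\mR$ according to the last letter. Rotating the words by one letter gives
\begin{equation}\label{eq:perm}
\mL X_\mL=X\cap(0,1),\qquad \mR X_\mR=X\cap(1,\infty).
\end{equation}
Hence $\mL$ and $\mR$ map every gap into a gap. Also $\min X\in X_\mR$ and $\max X\in X_\mL$. The gap of $1$ is called \emph{central}, the first and last gaps are the \emph{end gaps}, and the other $\#X-2$ gaps are \emph{ordinary}. Note that $\mL x$ is central only for $x$ in the last gap, and $\mR x$ only for $x$ in the first.

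\subsection{The group of a modular link}

By Ghys' theorem \cite{Gh}, up to a mirror image and a global change of orientation, $K$ is the closure of the following Lorenz braid. Each $x\in X_\mL$ at the bottom is joined by a straight strand to $\mL x$ at the top, and each $x\in X_\mR$ to $\mR x$. The $\mL$-strands pass over the $\mR$-strands. Groups of Lorenz links were first studied in \cite{BW}; the form we need comes from the Dehn presentation.

\begin{lemma}\label{lem:pres}
The first two assertions of Theorem~\ref{thm:A} hold.
\end{lemma}

\begin{proof}
Let $y_{i,j}$ be the Dehn generator of the region of the braid diagram that has $i$ $\mL$-strands and $j$ $\mR$-strands on its left. The relations consist of $y_{0,0}=1$, the identification of the top regions with the bottom regions, and
\[
y_{i,j}\,y_{i-1,j}^{-1}=y_{i,j-1}\,y_{i-1,j-1}^{-1}
\]
at each crossing. Each crossing relation eliminates the region just below that crossing. With $p=\#X_\mL$, the result is $y_{i,j}=y_{i,0}\,y_{p,0}^{-1}\,y_{p,j}$, which involves only top regions. Let $y(x)$ denote the top region at the gap of $x$. By \eqref{eq:perm}, the identifications read $y(x)=y(\mL x)y(1)^{-1}y(\mR x)$.

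For $g(x)=y(x)^{-1}y(1)$ these become \eqref{eq:three}, together with $g(1)=1$. The latter is \eqref{eq:three} for an end gap. The relation $y_{0,0}=1$ eliminates $y(1)$. Finally, the fibration induces the total linking number with $K$, which for $y(x)$ is $\#(X\cap(0,x))$ up to a global sign.
\end{proof}

\subsection{The fiber and the monodromy}\label{sec:fiber}

Put $\br x=\max(x,1/x)$ and $\mu(x)=|m(x)|$, and define
\[
(Ax,\,Bx,\,u(x))=\begin{cases}(\mR x,\,\mL x,\,g(x))&\text{if }x>1,\\ (\mL x,\,\mR x,\,g(x)^{-1})&\text{if }x<1.\end{cases}
\]
Then $Ax$ is on the same side of $1$ as $x$, with $\br{Ax}=\br x+1$, while $Bx$ is on the other side, with $\br{Bx}=1+1/\br x$. The presentation now has a generator $u(x)$ of degree $\mu(x)>0$ for each noncentral gap, and the relations
\begin{equation}\label{eq:pos}
u(2)=u(1/2),\qquad u(Ax)=u(x)\,u(Bx)\quad(x\text{ in an ordinary gap}).
\end{equation}

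Let $V$ be the set of noncentral gaps, with those of $2$ and $1/2$ identified to one element $*$. Let $Y$ be the complex with one vertex, an edge for each element of $V$, and a triangle for each ordinary gap, attached according to \eqref{eq:pos}. Its universal cover $\widetilde Y$ has vertex set $G$. We extend $\deg$ to a height function on $\widetilde Y$ that is affine on cells. The triangle $\Delta(g,x)$ with \emph{label} $x$ has bottom vertex $g$, middle vertex $gu(x)$ and top vertex $gu(Ax)$. Its \emph{long side} joins bottom to top, and its horizontal sections are its \emph{slices}.

We use the Morse theory of Bestvina--Brady \cite{BB}. The \emph{ascending link} of a vertex is the graph on $V$ with an edge from $x$ to $Ax$ for each ordinary gap. The \emph{descending link} has instead an edge from $Ax$ to $Bx$.

\begin{lemma}\label{lem:trees}
Both links are trees.
\end{lemma}

\begin{proof}
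Both have $\#X-1$ vertices and $\#X-2$ edges, so it suffices to prove connectedness. Iterating $A$ leads from any ordinary gap to an end gap. Thus the ascending link consists of two trees, rooted at the end gaps and glued at $*$.

Next, cut the central gap in two at $1$ and join $\mL I$ to $\mR I$ for every gap $I$. Every vertex is reached, and by \eqref{eq:perm} the edges of consecutive gaps share a vertex. So this graph is connected. The two halves of the central gap are leaves. Removing them and contracting the edge given by the central gap leaves the descending link.
\end{proof}

Let $\cT_t\subset\widetilde Y$ be the level set of height $t$, a graph whose edges are slices. For $k\in\Z$, the part of $\widetilde Y$ between heights $k$ and $k+1$ is the double mapping cylinder of
\[
\cT_k\longleftarrow\cT_{k+1/2}\longrightarrow\cT_{k+1}.
\]
The left map collapses the ascending links of the vertices of height $k$, and the right map collapses the descending links of those of height $k+1$. Both are homotopy equivalences by Lemma~\ref{lem:trees}. Hence each $\cT_k$ is homotopy equivalent to $\widetilde Y$, and so is a tree. The fiber group $N=\ker\deg$ acts freely on it, and we put $\cG=N\backslash\cT_0$.

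We invert the left map by using $*$ as the base point of each ascending link. This gives $G$-equivariant maps $\psi\colon\cT_k\to\cT_{k+1}$, described as follows.
\begin{itemize}
\item A point inside an edge of $\widetilde Y$ moves one unit up that edge. A vertex of $\widetilde Y$ moves one unit up the edge $*$.
\item A slice goes to the next slice of its triangle, which may be a point. If it ends at the middle vertex of $\Delta(g,x)$, its image is continued by the slices along the path from $Bx$ to $*$ in the ascending link of that vertex.
\end{itemize}
We also write $\psi$ for the induced map $\cG\to\cG$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By construction, the mapping torus of $\psi$ is homotopy equivalent to $Y$, compatibly with $\deg$. So $\psi$ and $f$ induce the same outer automorphism of $N$. Since $\cG$ and the fiber are aspherical, the theorem follows from Lemma~\ref{lem:pres}.
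\end{proof}

\subsection{Fixed points}

\begin{definition}
A \emph{move} takes $x\ne1$ to a point $x'$ on the other side of $1$. It is either a \emph{step}, with $\br{x'}=n+1/\br x$ for an integer $n\ge1$, or a \emph{jump}, with $\br{x'}=n$ for an integer $n\ge2$.
\end{definition}

A step is the map $A^{n-1}B$, which equals $\mL^n$ for $x>1$ and $\mR^n$ for $x<1$. So every move takes an ordinary gap into a gap. In the ascending link, one can go from $Bx$ outward to an end gap and then inward to $*$. Up to backtracking, the path in the definition of $\psi$ therefore has one edge for each move from $x$ to an ordinary gap. Steps are traversed outward and jumps inward.

A fixed point of $f^k$ determines a closed orbit in the mapping torus, and hence a conjugacy class $\mathfrak c$ of degree $k$ in $G$. Let $\ind\mathfrak c$ be the total index of the fixed points belonging to $\mathfrak c$. The Nielsen classes belonging to $\mathfrak c$ are permuted transitively by $f$ and have equal indices. Thus
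\begin{equation}\label{eq:logzeta}
\log\zeta_K(t)=\sum_{\deg\mathfrak c>0}\frac{|\ind\mathfrak c|}{\deg\mathfrak c}\,t^{\deg\mathfrak c}.
\end{equation}
These indices may be computed from $\psi$ by the Reidemeister trace formula \cite[Section~1]{Ji}. Choose a lift $e\subset\cT_0$ of each cell of $\cG$. Then $\ind\mathfrak c$ is the sum, over these $e$ and over $g\in\mathfrak c$, of $(-1)^{\dim e}$ times the coefficient of $ge$ in the cellular chain $\psi^k(e)$.

\begin{proposition}\label{prop:trace}
As formal sums of conjugacy classes,
\[
\sum_{\deg\mathfrak c>0}\frac{\ind\mathfrak c}{\deg\mathfrak c}\,\mathfrak c
=\sum_{j\ge1}\frac{[u(2)^j]}{j}-\sum_{q\ge1}\frac1q\sum(-1)^{\#\mathrm{jumps}}\,[u(I_1)\cdots u(I_q)].
\]
The inner sum runs over the closed chains $I_1\to\dots\to I_q\to I_1$ of moves through ordinary gaps.
\end{proposition}

\begin{proof}
The only periodic vertices of $\cG$ lie on the edge $*$, and they give the first sum. For the edges, orient every slice away from the long side. A triangle $\Delta(g,I)$ reaches its middle vertex $\mu(I)$ units above its bottom. There it produces $\Delta(gu(I),I')$ for each move $I\to I'$, with sign $-1$ for a step and $+1$ for a jump. Since moves change sides, $q$ is even in a closed chain, and the total sign is as stated. Finally, marking one of $k$ times with weight $1/k$ is equivalent to marking one of $q$ moves with weight $1/q$.
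\end{proof}

\section{Dilatations and dynamical zeta functions}\label{sec:3}

The function $\log x$ satisfies the same three-term relation as $m$. We consider links for which $m$ is close to a multiple of it.

\begin{definition}
A sequence of modular links with $\kappa\to\infty$ is \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] $m(x)/\kappa\to\log x$ for every $x>0$.
\item[(R2)] There is $y_0$ such that, for all but finitely many $K$, we have $\mu(x)\ge\frac49\kappa\log\br x$ whenever $x$ lies in an ordinary gap and $\br x\ge y_0$.
\end{enumerate}
\end{definition}

Throughout this section $K$ runs through a regular sequence, and ``large $K$'' means all but finitely many. By monotonicity, (R1) holds locally uniformly, and any two given points are separated by $X$ for large $K$. The constant in (R2) is chosen because $s_0>9/4$, which follows from $\zeta(5/4)>4>2\zeta(9/4)$.

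\subsection{Noncommutative Dedekind symbols $w(r)$}

Give a pair of Farey neighbors $r'<r''$ in $[0,1]$, with denominators $c'$ and $c''$, the label $c''/c'$. By \eqref{eq:three} and induction over mediants, there is a unique map $w\colon\Q\cap[0,1]\to G$ with $w(0)=w(1)=1$ and
\[
w(r'')=w(r')\,g(c''/c')
\]
for all such pairs. It is an analogue of Manin's noncommutative Dedekind symbols \cite{Man}. From (R1), by telescoping,
\begin{equation}\label{eq:degw}
\deg w(a/c)\,/\,\kappa\longrightarrow\log c\qquad(\gcd(a,c)=1).
\end{equation}
A \emph{block} is the sequence of points $x_1,\dots,x_p$ reached by one jump followed by $p-1\ge0$ steps.

\begin{lemma}\label{lem:blocks}
One can assign to each block a reduced fraction $r=a/c\in(0,1)$ with
\[
u(x_1)\cdots u(x_p)=w(r),\qquad \br{x_1}\cdots\br{x_p}=c,
\]
so that each $r$ comes from exactly two blocks. For $r\ne1/2$ these two blocks begin on the same side of $1$ and end on opposite sides. For $r=1/2$ they are $(2)$ and $(1/2)$.
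\end{lemma}

\begin{proof}
Let $r$ have Farey parents $r'<r<r''$, with denominators $c'$ and $c''$. The neighbors of $r$ with larger denominator have denominators $nc+c'$ on the left and $nc+c''$ on the right, where $n\ge1$. Hence the blocks are exactly the label sequences of the walks in the Farey graph that start at $0$ or $1$, increase the denominator, and change direction at every vertex. We assign to a block the endpoint of its walk. The two identities follow by telescoping.

A walk ending at $r$ is determined by whether it arrives from $r'$ or from $r''$. It starts at $0$ if $r<1/2$ and at $1$ if $r>1/2$. An edge is traversed to the right exactly when its label exceeds $1$, which gives the assertions about sides.
\end{proof}

\subsection{Upper bounds}

A \emph{cycle} of even length $q$ consists of a starting side and a sequence of $q$ moves, repeated periodically. It has a unique periodic orbit $x_1,\dots,x_q$, because the composite of the moves is either constant or an increasing contraction. In a closed chain as in Proposition~\ref{prop:trace}, the closure of $I_1$ must contain $x_1$. So a cycle underlies at most two closed chains. For a fixed cycle and large $K$, there are two if $x_1\in X$ and one otherwise, and their degrees are asymptotic to $\kappa\sum_i\log\br{x_i}$.

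\begin{lemma}\label{lem:upper}
Let $s>s_0$ and $t=e^{-s/\kappa}$. Then $\lambda(K)\le1/t$ for large $K$. Moreover, for every $\epsilon>0$ there is a finite set of cycles such that, for large $K$, the sum of $t^{\deg}$ over the closed chains of all other cycles is less than $\epsilon$.
\end{lemma}

\begin{proof}
Put $\omega_K(x)=t^{\mu(x)}$ on the ordinary gaps and $\omega_K=0$ elsewhere. Let $\delta_K(n)$ be the supremum of $\max(0,\omega_K(x)-\br x^{-s})$ over $n\le\br x<n+1$. By (R1), $\delta_K(n)\to0$ for each $n$. By (R2), $\delta_K(n)\le n^{-4s/9}$ for $n\ge y_0$. Since $4s/9>1$, we get $\sum_n\delta_K(n)\to0$.

In the variable $y=\br x$, the weight $\omega_K$ is dominated by $\bar\omega_K(y)=y^{-s}+\delta_K(\lfloor y\rfloor)$. Apply the same moves to two starting points, obtaining $y_1,y_2,\dots$ and $y_1',y_2',\dots$. Then $\lfloor y_i\rfloor=\lfloor y_i'\rfloor$. Also $\sum|y_i-y_i'|$ is bounded, since two successive steps contract by a factor of at least $4$. As $\log\bar\omega_K$ is $s$-Lipschitz on each $[n,n+1)$, we have
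\begin{equation}\label{eq:dist}
\prod_i\bar\omega_K(y_i)\ll_s\prod_i\bar\omega_K(y_i').
\end{equation}
The same holds for the weight $y^{-s}$.

For bounded functions $F$ on $(1,\infty)$, put $\cM F(y)=\sum_{y\to y'}y'^{-s}F(y')$, summed over all moves. Define $\cM_K$ in the same way with the weight $\bar\omega_K$. Then $\|\cM_K-\cM\|\le2\sum_n\delta_K(n)\to0$. Let $W(y)$ be the sum of $\prod y_i^{-s}$ over all finite sequences of steps from $y$, including the empty one. Lemma~\ref{lem:blocks} gives $\sum_{n\ge2}n^{-s}W(n)=E(s)$. Hence $1\le W\ll1$ by \eqref{eq:dist}, and
\[
\cM W=W-1+E(s).
\]
Since $E(s)<1$, there is $\theta<1$ with $\cM_KW\le\theta W$ for large $K$. Therefore $\cM_K^q1\ll\theta^q$, uniformly in large $K$.

Let $e$ be an edge of $\cG$. Each edge of the path $\psi^k(e)$ comes from a chain of moves $I_0\to\dots\to I_q$ through ordinary gaps with $k=\sum\mu(I_i)+O_K(1)$. So $\sum_kt^k|\psi^k(e)|\ll_K\sum_q\theta^q<\infty$, which gives $\lambda(K)\le1/t$.

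By \eqref{eq:dist}, the closed chains of length $q$ have total weight $O(\theta^q)$. For fixed $q$, a chain whose moves use the integers $n_1,\dots,n_q$ has weight at most $\prod(n_i^{-s}+\delta_K(n_i))$. The sum of these products has uniformly small tails, and the last assertion follows.
\end{proof}

\subsection{Lower bounds}

For a geodesic segment $\alpha$ between vertices of the tree $\cT_k$, let $\psi_\#\alpha\subset\cT_{k+1}$ be the geodesic between the images of its endpoints. The lengths of $\psi_\#^k\alpha$ have growth rate at most $\lambda(K)$, since $\psi$ represents the monodromy on the finite graph $\cG$.

\begin{lemma}\label{lem:evolve}
If $\alpha$ crosses a triangle, then its successive images under $\psi_\#$ cross that triangle in the same direction until its top vertex is reached. If $\alpha$ passes through a vertex $g$ of $\widetilde Y$ from a triangle with label $x$ to one with label $x'$, then $\psi_\#\alpha$ contains the slices along the geodesic from $Bx$ to $Bx'$ in the ascending link of $g$.
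\end{lemma}

\begin{proof}
A slice ending at a vertex of $\widetilde Y$ ends at the middle vertex of its triangle. Raise the slices of $\alpha$ to height $k+1/2$ and connect them by geodesics in the ascending links. If an endpoint is a vertex of $\widetilde Y$, continue there to $*$. The resulting path has no backtracking. Collapsing subtrees of a tree takes geodesics to geodesics, so its image in $\cT_{k+1}$ is $\psi_\#\alpha$.
\end{proof}

Fix an integer $C\ge3$, and take $K$ so large that
\begin{equation}\label{eq:sep}
\text{the $x$ for which $\br x\le C+1$ is rational with denominator $\le C$ lie in distinct gaps.}
\end{equation}
A \emph{letter} is a fraction in $(0,1)$ with denominator at most $C$. For a word in such letters, put $w(r_1\cdots r_j)=w(r_1)\cdots w(r_j)$. For $g\in G$, let $\Sigma(g)\subset\cT_{\deg g+1}$ be the oriented segment that crosses, in this order,
\[
\Delta(g,C),\ \dots,\ \Delta(g,3),\ \Delta(g,2),\ \Delta(g,1/2),\ \Delta(g,1/3),\ \dots,\ \Delta(g,1/C).
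\]
The key fact is that this segment reproduces itself once for every letter, whatever surrounds it.

\begin{proposition}\label{prop:repro}
Let $\alpha$ be a segment containing $\Sigma(g)$, and let $r=a/c$ be a letter whose parents $r'<r''$ have denominators $c',c''$. The image of $\alpha$ at height $\deg(gw(r))$ passes through $gw(r)$, between triangles with labels $c/c'$ and $c''/c$. The next image contains $\Sigma(gw(r))$, with the direction reversed.
\end{proposition}

\begin{proof}
Orient $\alpha$ like $\Sigma(g)$. Say that a triangle with label $x$ is crossed \emph{rightward} if it is crossed away from the long side when $x>1$, or toward the long side when $x<1$. Consider the pairs of Farey neighbors in $[0,1]$ with denominators at most $C$, other than $(0,1)$. Such a pair and its mediant are mapped by $r\mapsto gw(r)$ to the vertices of a triangle of $\widetilde Y$ with the same label. Its bottom corresponds to the member with the smaller denominator.

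We show by induction on that denominator that all these triangles are crossed rightward by the images of $\alpha$. The induction step will also give the proposition. For the bottoms $0$ and $1$, the triangles are those of $\Sigma(g)$.

Let $r$ be a letter. The triangles of $(r',r)$ and $(r,r'')$ have labels $c/c'>1$ and $c''/c<1$, and both have middle vertex $gw(r)$. By induction, the segment at the height of $gw(r)$ crosses the first toward this vertex and the second away from it. In a tree, these two slices must then be consecutive.

By Lemma~\ref{lem:evolve}, the next segment contains the geodesic from $B(c/c')<1$ to $B(c''/c)>1$ in the ascending link. This geodesic runs outward along the edges with $x<1$ and $\br x=n+c'/c$, and then inward to $*$ along those with $x=1/n$. It continues outward along the edges with $x=n$, and finally inward along those with $x=n+c''/c$. By \eqref{eq:sep}, an edge with $n\le C$ belongs to only one of these four families, so all such edges occur. The second and third parts contain $\Sigma(gw(r))$ reversed. The first and fourth parts are crossed rightward, and they include all our triangles with bottom $r$.
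\end{proof}

\begin{proposition}\label{prop:free}
Under \eqref{eq:sep}, distinct words have distinct images under $w$. Moreover, the images of two nonempty words whose lengths have different parity are not conjugate in $G$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:repro} repeatedly to the images of $\Sigma(1)$. They pass through $w(r_1\cdots r_j)$, and one of the two adjacent triangles has the label $c/c'>1$ belonging to $r_j=a/c$. By \eqref{eq:sep}, this triangle determines $c$ and $c'$. It therefore determines $r_j$, because $ac'\equiv1\pmod c$. The first assertion follows by induction.

Now let $v$ be the image of a word of length $j\ge1$, and put $k=\deg v$. The map $\Psi=v^{-1}\psi^k$ is a quasi-isometry of $\cT_1$. On the space of ends $\partial N$, it induces the action of $v^{-1}$ that comes from conjugation on $N$. The segment $\alpha_i=v^{-i}\psi_\#^{ik}\Sigma(1)$ contains $\Sigma(1)$, and we orient it like $\Sigma(1)$. By Proposition~\ref{prop:repro}, $\Psi$ takes the endpoints of $\alpha_i$ to those of $\alpha_{i+1}$ in the same order if $j$ is even, and in the opposite order if $j$ is odd.

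The segment $\alpha_i$ also contains $\Sigma(v^{-i}v')$ for every image $v'$ of a word with $\deg v'=ik$. These collections increase with $i$. Their sizes are unbounded, by the first assertion and because there are at least two letters. Hence, on at least one side of $\Sigma(1)$, the endpoints of $\alpha_i$ converge to an end $\xi$. If $j$ is even, then $\Psi\xi=\xi$. If $j$ is odd, then $\Psi\xi$ lies on the other side of $\Sigma(1)$ and $\Psi^2\xi=\xi$.

The fiber is an oriented surface, so $\partial N$ has a cyclic order. This order is preserved by $G$, since $f$ preserves orientation. A bijection preserving a cyclic order cannot fix one point and interchange two others. This proves the second assertion.
\end{proof}

\subsection{Passage to the limit}

\begin{theorem}\label{thm:regular}
Along every regular sequence, $\kappa\log\lambda(K)\to s_0$. Suppose in addition that each fixed modular knot lies in $K$ for all large $K$ \textup{(}put $\nu=2$\textup{)}, or that each lies in only finitely many $K$ \textup{(}put $\nu=1$\textup{)}. Then the conclusion of Theorem~\ref{thm:C} holds.
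\end{theorem}

\begin{proof}
Lemma~\ref{lem:upper} gives $\limsup\kappa\log\lambda\le s_0$. Let $2<s<s_0$, and choose $C$ with $\sum_{c=2}^C\varphi(c)c^{-s}>1$. With $t=e^{-s/\kappa}$, \eqref{eq:degw} shows that the sum of $t^{\deg w(r)}$ over all letters exceeds $1$ for large $K$. The corresponding sum over all words then diverges. By Propositions~\ref{prop:repro} and~\ref{prop:free}, the image of $\Sigma(1)$ at height $k$ has at least as many vertices as there are words of degree $k$. Hence $\lambda\ge1/t$, which proves the first assertion.

Now let $s>s_0$ and $t=e^{-s/\kappa}$. We identify the cycles in Proposition~\ref{prop:trace}.

A cycle with $j\ge1$ jumps is a cyclic concatenation of $j$ blocks, each beginning on the side opposite to the end of the previous one. By Lemma~\ref{lem:blocks}, a sequence of fractions $r_1,\dots,r_j$, not all equal to $1/2$, comes from exactly one such concatenation. Indeed, the blocks are determined successively by going backward from a fraction other than $1/2$. Marking a jump instead of a move, we get the term
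\begin{equation}\label{eq:wordterm}
\frac{(-1)^{j+1}}{j}\,[w(r_1\cdots r_j)].
\end{equation}
If all $r_i=1/2$, there are two concatenations for even $j$ and none for odd $j$. Together with $[u(2)^j]/j$, they again give \eqref{eq:wordterm}.

In a cycle without jumps, the moves compose to a word in $\mL$ and $\mR$. It represents a power $\gamma^j$ of a primitive class, and its attracting fixed point is $x_1$. A step has derivative $-y^{-2}$ in $y=\br x$, so $\prod\br{x_i}=e^{j\ell_\gamma/2}$. Also $x_1\in X$ exactly when $C_\gamma\subset K$. For large $K$, the power $\gamma^j$ therefore contributes $\nu$ terms, each with coefficient $-1/j$ and degree asymptotic to $\kappa j\ell_\gamma/2$.

Fix $C$. Keep the words of length at most $C$ with denominators at most $C$, and the powers with $j\ell_\gamma\le C$. For large $K$, no two of these terms with opposite signs lie in the same conjugacy class. For two words, this is Proposition~\ref{prop:free}. For a word and a power, the degrees differ by \eqref{eq:degw}, because $e^{j\ell_\gamma/2}$ is irrational. By Lemma~\ref{lem:upper}, the discarded terms have arbitrarily small total weight when $C$ is large. Thus \eqref{eq:logzeta} gives
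\[
\log\zeta_K(t)\longrightarrow\sum_{j\ge1}\frac{E(s)^j}{j}+\nu\sum_\gamma\sum_{j\ge1}\frac{e^{-sj\ell_\gamma/2}}{j}=\log\frac{\zeta_{\mathrm{geo}}(s/2)^\nu}{1-E(s)}.
\]
This is the required limit for real $s$. The series \eqref{eq:logzeta} has nonnegative coefficients, so Vitali's theorem extends it to $\operatorname{Re}s>s_0$.
\end{proof}

\section{Regular sequences of modular links}\label{sec:4}

We say that a sequence of links \emph{equidistributes} if their normalized length measures converge weakly to the Haar probability measure on $\SL_2(\Z)\backslash\SL_2(\R)$. By Duke's theorem \cite{Du}, in the form proved in \cite{ELMV}, the union of the closed geodesics of discriminant $D$ equidistributes as $D\to\infty$ through all nonsquare discriminants. A \emph{run} of $K$ is a maximal string of equal letters in one of its cyclic $\mL\mR$-words.

\begin{lemma}\label{lem:R1}
Equidistribution implies \textup{(R1)}.
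\end{lemma}

\begin{proof}
The unit vectors on the imaginary axis that point to the right form a section of the flow, parametrized by the endpoints $w^-<0<w^+$ of their geodesics. The set $X$ lists the values of $w^+$ at which $K$ meets this section. Haar measure is $3\pi^{-2}(w^+-w^-)^{-2}\,dw^-dw^+dt$. Using thin flow boxes, we see that the number of intersections with $w^+\in[a,b]$ and $w^-\in[-M,-1/M]$ is asymptotic to $\kappa\iint(w^+-w^-)^{-2}\,dw^-dw^+$. This integral tends to $\log(b/a)$ as the integer $M$ tends to infinity.

The other intersections with $w^+\in[a,b]$ belong to words ending in $\mL^M$ or $\mR^M$. Each run of length at least $M$ gives $O_{a,b}(1)$ of them. There are at most $\ell(K)/(2\log M)$ such runs, since $e^{\ell_\gamma/2}=\prod\br{x_i}$ exceeds the product of the run lengths of $\gamma$.
\end{proof}

\subsection{All knots of bounded length}

\begin{lemma}\label{lem:a}
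The links in case \textup{(a)} equidistribute and are regular.
\end{lemma}

\begin{proof}
Geodesics of the same discriminant have the same length. So $K$ is a union of complete discriminants, and Duke's theorem gives equidistribution. Put $U=e^{T/2}$. The prime geodesic theorem $\ell(K)\sim e^T$ (see \cite{Sa}) gives $\kappa\sim3U^2/\pi^2$. The set $X$ is invariant under $x\mapsto1/x$ and lies in $(0,U+1)$. It therefore suffices to bound $\mu(y)$ from below for $3\le y\le U$.

Take coprime $a,c$ with $U/y\le c\le U/3$ and $2c<a\le U$. There are at least $(U-a)/c-1$ integers $1\le d\le U-a$ with $ad\equiv1\pmod c$. Each gives a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ with positive entries, trace at most $U$, and attracting fixed point in $(b/d,a/c)\subset(1,y)$. By the divisor bound, only $O(U^{1+\epsilon})$ of these matrices are proper powers. Summing over $a$ in intervals of length $c$, we obtain
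\[
\mu(y)\ge\sum_{U/y\le c\le U/3}\frac{\varphi(c)(U-3c)^2}{2c^2}-O(U^2)=\frac{3U^2}{\pi^2}\log y-O(U^2).
\]
This implies (R2).
\end{proof}

\subsection{Real quadratic fields}

\begin{lemma}\label{lem:b}
The links $K_D$ are regular.
\end{lemma}

\begin{proof}
Condition (R1) follows from Duke's theorem. Let $\chi$ be the character of $\Q(\sqrt D)$. The class number formula gives
\begin{equation}\label{eq:cnf}
\ell(K_D)=4h_D\log\varepsilon_D=2\sqrt D\,L(1,\chi),\qquad \kappa=\sqrt D\,L(1,\chi)/\zeta(2).
\end{equation}
The set $X$ consists of the numbers $(b+\sqrt D)/(2a)$ with $a>0$, $|b|<\sqrt D$ and $b^2\equiv D\pmod{4a}$. It lies in $(0,\sqrt D)$ and is invariant under $x\mapsto1/x$. Let $\varrho(a)$ be the number of solutions $b$ modulo $2a$ of this congruence. Each solution contributes to $X$ the part of a coset of $\Z$ lying in $(0,\sqrt D/a)$. Hence
\begin{equation}\label{eq:muD}
\mu(y)\ge\sum_{\sqrt D/y<a\le\sqrt D}\varrho(a)\Bigl(\frac{\sqrt D}{a}-2\Bigr)\qquad(y>1).
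\end{equation}

We use the following consequence of the Burgess bound \cite[Proposition~3.1]{Po}. For each $\epsilon>0$ there is $\eta>0$ such that
\[
\sum_{n\le x}\sum_{d\mid n}\chi(d)=L(1,\chi)\,x+O_\epsilon(x^{1-\eta})\qquad(x\ge D^{1/4+\epsilon}).
\]
Since $\sum\varrho(a)a^{-s}=\zeta(s)L(s,\chi)/\zeta(2s)$, M\"obius inversion expresses $\sum_{a\le x}\varrho(a)$ through these sums at $x/k^2$. For $x\ge D^{0.26}$, we apply the estimate with $\epsilon=0.005$ when $k\le x^{1/200}$, and the divisor bound otherwise. Together with Siegel's bound $L(1,\chi)\gg_\epsilon D^{-\epsilon}$, this gives
\[
\sum_{a\le x}\varrho(a)=(1+o(1))\frac{\kappa x}{\sqrt D},\qquad\text{uniformly for }x\ge D^{0.26}.
\]
Partial summation in \eqref{eq:muD} yields $\mu(y)\ge\kappa((1-o(1))\log y-3)$ for $y\le D^{0.24}$. For $D^{0.24}\le y\le\sqrt D$, monotonicity then gives $\mu(y)\ge(0.48-o(1))\kappa\log y$. As $0.48>4/9$, condition (R2) holds.
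\end{proof}

\subsection{Individual knots}

\begin{lemma}\label{lem:c}
There is a set of modular knots of density one which, ordered by length, is regular.
\end{lemma}

\begin{proof}
By a diagonal argument, it suffices to prove that (R1) and (R2) hold in probability, with a fixed $y_0$, among the $\asymp e^T/T$ knots with length in $[T-1,T]$.

Take any subcollection of positive proportion. By Lemma~\ref{lem:a}, every weak limit of its averaged length measures is an invariant probability measure bounded by a multiple of Haar measure. By ergodicity, it is Haar measure. Thus individual knots equidistribute in probability, and Lemma~\ref{lem:R1} gives (R1).

An $\mR$-run of length $n$ gives one point of $X$ in each of $(1,2),\dots,(n,n+1)$. Hence, for integers $y\ge2$,
\begin{equation}\label{eq:runs}
\mu(y)\ge\sum_{\mR\text{-runs}}\min(n,y)-\mu(2),
\end{equation}
and similarly for $\mu(1/y)$ and the $\mL$-runs. The total number of runs is $2\mu(2)$. By (R1), it exceeds $q=2\lfloor0.99\cdot3\pi^{-2}T\log2\rfloor$ for almost all our knots.

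Under the Gauss measure, the partial quotients $n_i$ of a real number are exponentially $\psi$-mixing \cite[Chapter~1]{IK}. The variable $\min(n_i,y)$ has mean $\log_2(y+1)$ and variance $O(y)$. Sum it over the even, or over the odd, indices $i\le q$. By Chebyshev's inequality, outside a set of measure $O(T^{-1/2})$, both sums are at least $0.99(q/2)\log_2y$ for all powers of two $y\le\sqrt T$.

A knot with a marked run determines, by its run lengths, a continued fraction cylinder of measure $\asymp e^{-T}$. These cylinders have bounded overlap. Suppose that a knot has at least $q$ runs, and that the sum of $\min(n,y)$ over its $\mR$-runs or its $\mL$-runs is below the above bound for one of these $y$. Then all its cylinders lie in the exceptional set. So there are only $O(e^TT^{-1/2}/q)=o(e^T/T)$ such knots.

For almost all knots, \eqref{eq:runs} and monotonicity now give $\mu(x)\ge\kappa(0.97\log\br x-O(1))$ for $\br x\le\sqrt T$. By monotonicity again, (R2) holds for $\br x\le T^{1.05}$, since $0.485/1.05>4/9$. Beyond this range we use $\mu(x)\ge\br x-2$, which holds in every ordinary gap by \eqref{eq:perm}.
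\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:B} and~\ref{thm:C}]
By Lemmas~\ref{lem:a}, \ref{lem:b} and~\ref{lem:c}, Theorem~\ref{thm:regular} applies in all three cases. A fixed modular knot eventually belongs to $K$ in case (a), and eventually does not in cases (b) and (c). The formula for $h_D\log\varepsilon_D\cdot\log\lambda(K_D)$ follows from \eqref{eq:cnf}.
\end{proof}

\begin{example}
Let $K=C_\gamma$ with $\gamma=\mL^2\mR\mL\mR$. There are six gaps $I_0,\dots,I_5$, on which $m$ takes the values $-3,\dots,2$. With $u_i=u(I_i)$, the relations \eqref{eq:pos} are
\[
u_5=u_1,\qquad u_0=u_1u_4,\qquad u_0=u_2u_5,\qquad u_5=u_4u_2.
\]
They reduce to $u_4u_2u_4=u_2u_4u_2$, which presents the trefoil group. The only primitive closed chain consists of the step $I_1\to I_4$ and the jump $I_4\to I_1$, and it has degree $3$. Since $\mu(2)=2$, Proposition~\ref{prop:trace} gives
\[
\exp\sum_{\mathfrak c}\frac{\ind\mathfrak c}{\deg\mathfrak c}\,t^{\deg\mathfrak c}=\frac{1+t^3}{1-t^2}=\frac{1-t+t^2}{1-t}.
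\]
The last numerator is the Alexander polynomial of the trefoil, as the Lefschetz formula requires.
\end{example}

\end{document}
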